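\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\R{\mathbf{R}}
\newcommand\N{\mathcal{N}}
\newcommand\Lag{\mathcal{L}}
\newcommand\Lim{\mathcal{T}}
\newcommand\Con{\mathcal{C}}
\newcommand\eps{\varepsilon}
\newcommand\uL{\underline{L}}
\newcommand\sd{\partial\!\!\!/}
\newcommand\ee{\mathfrak{e}}
\newcommand\loc{\mathrm{loc}}
\newcommand\rad{\mathrm{rad}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Wave maps into arbitrary closed targets]{Asymptotic decomposition and soliton resolution for wave maps into arbitrary closed targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider smooth wave maps from $\R^{1+2}$ into an arbitrary closed Riemannian manifold, with no symmetry and no restriction on the energy. We show that as the maximal time is approached, the solution splits in the energy norm into radiation and finitely many lumps, each with a fixed mass and a fixed subluminal velocity. In particular no energy concentrates on the light cone at a singularity. Along a set of times of logarithmic density one the lumps resolve into Lorentz transformed harmonic spheres. The remainder always tends to zero in a scale-invariant Morrey norm, and it tends to zero in energy if the gradient grows at most polynomially. For faster concentration we do not rule out energy in the necks between the spheres.
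\end{abstract}

\maketitle

\section{Introduction}

\subsection{Wave maps of large energy}

Let $\N$ be a closed Riemannian manifold, isometrically embedded in $\R^d$. A \emph{wave map} is a smooth map $\phi$ from a region of $\R^{1+2}$ to $\N$ such that $\Box\phi=(-\partial_t^2+\Delta)\phi$ is normal to $\N$ at $\phi$. We call $\phi$ \emph{classical} if it is defined on a time slab and is constant outside a compact set at each time. Write $\nabla=(\partial_t,\partial_1,\partial_2)$ and $e=\frac12|\nabla\phi|^2$. The energy $E=\int e\,dx$ is conserved and scale invariant.

A \emph{harmonic sphere} is a non-constant harmonic map $Q:\R^2\to\N$ of finite energy $E(Q)$. For a velocity $|\ell|<1$ it gives the travelling wave map
$$Q_\ell(t,x)=Q\big(x^\perp+\gamma_\ell(x^\parallel-\ell t)\big),\qquad \gamma_\ell=(1-|\ell|^2)^{-1/2},$$
where $x=x^\parallel+x^\perp$ is the splitting of $x$ along $\ell$.

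Tao's proof of global regularity for hyperbolic targets rests on showing that there are no travelling, self-similar or light-speed solutions of finite energy \cite{T4}; see also \cite{KS}. For a general target the travelling solutions $Q_\ell$ do exist. Sterbenz and Tataru \cite{ST1,ST2} proved that a wave map which blows up or fails to scatter converges locally, after rescaling along some sequence, to one of them. The \emph{soliton resolution conjecture} asks for an account of all of the energy: it should divide between such travelling waves and radiation. This paper addresses that question for every closed target.

\subsection{Main results}

Let $\phi$ be a classical wave map with maximal interval $[0,T_+)$. Put $\tau=T_+-t$ if $T_+<\infty$, and $\tau=t$ if $T_+=\infty$. A \emph{radiation term} is a function $\Phi(t)\in L^2(\R^2)$ of the following kind.
\begin{itemize}
\item If $T_+<\infty$, then $\Phi=(\phi_1^*,\partial_1\phi_0^*,\partial_2\phi_0^*)$, where $(\phi_0^*,\phi_1^*)$ is a fixed pair of finite energy data that is smooth off a finite set.
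\item If $T_+=\infty$, then $\Phi(t)=\nabla\phi_L(t)$, where $\phi_L$ is an $\R^d$-valued finite energy solution of $\Box\phi_L=0$.
\end{itemize}

\begin{theorem}[Asymptotic decomposition]\label{main1}
There exist a radiation term $\Phi$, a radius $R(t)=o(\tau)$, and finitely many distinct lines $x_j(t)$ with velocities $|\ell_j|<1$ and masses $M_j>0$, with the following properties. The lines have the form $x_j(t)=x_j^*-\tau\ell_j$ if $T_+<\infty$, and $x_j(t)=t\ell_j$ if $T_+=\infty$. Writing $B_j(t)$ for the disc of radius $R(t)$ about $x_j(t)$, we have as $t\to T_+$
\begin{gather*}
\|\nabla\phi(t)-\Phi(t)\|_{L^2(\R^2\setminus\bigcup_jB_j(t))}\to0,\\
\int_{B_j(t)}\big(e,\,-\partial_t\phi\cdot\partial_x\phi\big)\,dx\to M_j\gamma_{\ell_j}(1,\ell_j).
\end{gather*}
\end{theorem}

These limits hold over all times, not only along a sequence. The second theorem looks inside the discs. Set
$$\Gamma(t)=\log\big(2+\tau\|\nabla\phi(t)\|_{L^\infty}\big).$$
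A set of times has \emph{logarithmic density one} if the corresponding set of values of $|\log\tau|$ has density one at infinity.

\begin{theorem}[Soliton resolution]\label{main2}
There is a set $\mathcal G$ of times, of logarithmic density one, such that every sequence $t_n\to T_+$ in $\mathcal G$ has a subsequence along which
$$\nabla\phi(t_n,x)=\Phi(t_n,x)+\sum_{i=1}^I\frac1{\lambda_n^i}\big(\nabla Q^i_{\ell_{j(i)}}\big)\Big(0,\frac{x-x_n^i}{\lambda_n^i}\Big)+w_n(x).$$
Here the $Q^i$ are harmonic spheres, $\lambda_n^i+|x_n^i-x_{j(i)}(t_n)|=o(\tau_n)$,
$$\frac{\lambda_n^i}{\lambda_n^k}+\frac{\lambda_n^k}{\lambda_n^i}+\frac{|x_n^i-x_n^k|}{\lambda_n^i}\to\infty\quad(i\ne k),$$
and the remainder obeys
\begin{equation}\label{remainder}
\sup_{x,r}\frac1r\int_{B(x,r)}|w_n|\to0,\qquad \|w_n\|_{L^2}^2=o\Big(1+\frac{\Gamma(t_n)}{|\log\tau_n|}\Big).
\end{equation}
In particular, suppose that $\|\nabla\phi(t)\|_{L^\infty}$ is bounded by a power of $\tau$ near $T_+$. Then $w_n\to0$ in $L^2$, and $M_j=\sum_{j(i)=j}E(Q^i)$.
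\end{theorem}

\begin{remark}
These results fall short of the full conjecture in two respects. We obtain the decomposition into spheres only for times in $\mathcal G$. And if the concentration is faster than every power of $\tau$, as for the solutions in \cite{Co}, we do not prove that $w_n\to0$ in $L^2$. Any energy in $w_n$ then lies in long annular necks inside the discs $B_j$. Theorem \ref{main1} and the first bound in \eqref{remainder} need no hypothesis on the rate. One cannot in general expect the spheres $Q^i$ to be independent of the sequence \cite{EM}.
\end{remark}

\subsection{Earlier work}

Blowup into $S^2$ was constructed in \cite{KST,RS,RR}. Colbrook \cite{Co} recently showed that it occurs for a large class of targets containing harmonic spheres. For equivariant maps into $S^2$, soliton resolution is a theorem of Duyckaerts, Kenig, Martel and Merle \cite{DKMM} and of Jendrej and Lawrie \cite{JL}.

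Without symmetry, the closest results are the following two. Grinis \cite{Gr} treated round sphere targets. Along one sequence of times he resolved the energy strictly inside the light cone into harmonic spheres, leaving a possible concentration of energy on the cone itself. His proof that the necks carry no energy uses the conservation laws of the sphere. Duyckaerts, Jia, Kenig and Merle \cite{DJKM} excluded concentration on the cone for blowup into $S^2$ with energy just above the ground state. They left open larger energies, other targets and global solutions. Theorem \ref{main1} settles the question of null concentration in all of these cases.

For related results on the energy-critical semilinear wave equation see \cite{DJKM0,CHS}, and for the harmonic map heat flow see \cite{JLS}.

\subsection{Method and organisation}

The starting point is the Morawetz identity used in \cite{ST2}. It shows that the solution looks like a finite set of free particles at most scales. It does not prevent masses and velocities from drifting over many scales, and for a general target no quantisation of mass is available to stop such a drift. Our main estimate, Proposition \ref{integrated}, shows that the energy between the particles is summable over dyadic scales. It is proved by comparison with the linear wave equation, and needs two new tools. One is a doubling estimate for collections of bubbles. The other is a linearisation which remains valid across a light cone carrying a large amount of energy.

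Several ingredients are borrowed. The compactness argument in Section \ref{notation} follows \cite{ST2}, and the description of the conical limits follows \cite{Gr}. Lemma \ref{channel} extends the channel of energy estimate of \cite{DJKM} to general targets, by their method. Our three-annulus arguments are in the manner of Simon \cite{Si}. The singular weight in Section \ref{decay-sec} is a relative of Alinhac's ghost weight \cite{Al}. The use of a Pohozaev identity on necks is familiar from \cite{DT}.

Sections \ref{notation} and \ref{vertex} set up the small energy theory and the rescaled limits. Section \ref{null-sec} excludes null concentration, using a Lorentz boost to reduce large energy to small energy. Sections \ref{doubling-sec} and \ref{decay-sec} contain the doubling estimate and the main estimate. The two theorems are proved in Sections \ref{proof1} and \ref{proof2}.

\section{Notation and basic estimates}\label{notation}

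\subsection{Conventions}

Implied constants may depend on $\N$ and on the energy bound $E$. We pass to subsequences without comment. The Minkowski metric is $g=-dt^2+dx^2$. With $(r,\vartheta)$ the polar coordinates of $x$, put
$$u=t-r,\quad L=\partial_t+\partial_r,\quad \uL=\partial_t-\partial_r,\quad \sd=r^{-1}\partial_\vartheta,\quad S=t\partial_t+r\partial_r.$$
Inside the cone $r<t$ we write $t=\rho\cosh y$, $r=\rho\sinh y$ and $X=S/\rho$. Thus $X$ is the unit normal to the hyperboloids $\rho=\mathrm{const}$.

\subsection{The stress-energy tensor}

Let
$$G_{\alpha\beta}=\partial_\alpha\phi\cdot\partial_\beta\phi,\qquad \Lag=\operatorname{tr}_gG=|\sd\phi|^2-L\phi\cdot\uL\phi,\qquad T=G-\tfrac12\Lag g.$$
The tensor $T$ is divergence free. For a vector field $Y$, write $T\cdot DY=T^{\alpha\beta}\partial_\alpha Y_\beta$. Then
\begin{equation}\label{cons}
\frac d{dt}\int T(\partial_t,Y)\,dx=-\int T\cdot DY\,dx,
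\end{equation}
and one computes
\begin{equation}\label{bulk}
T\cdot DX=\frac{|X\phi|^2}\rho,\qquad T\cdot DL=\frac{|\sd\phi|^2-\frac12\Lag}r,\qquad T\cdot D(r\partial_r)=|\partial_t\phi|^2.
\end{equation}
By the \emph{local energy estimate} we mean the bound for the energy on a spacelike surface, or the flux through a null surface, in terms of the energy on a surface in whose domain of dependence it lies. The flux density on the cones $u=\mathrm{const}$ is comparable to $|L\phi|^2+|\sd\phi|^2$. The null structure of the equation gives
\begin{equation}\label{nullform}
|\Box\phi|\lesssim|L\phi||\uL\phi|+|\sd\phi|^2.
\end{equation}

If wave maps $\phi_n$ have locally bounded energy, their tensors $G_n$ converge weakly to a positive semi-definite matrix $G$ of measures. The associated $T$ is divergence free. By \eqref{cons}, the densities of energy and momentum then converge weakly on each spacelike surface as well. We write $G[v]$, $T[v]$ and so on for the quantities attached to a particular function $v$.

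\subsection{Small energy}

We use the following form of the small energy theory of Tao \cite{T2} (for spheres) and Tataru \cite{Ta} (for general targets); see also \cite[\S\S2--3]{ST1}. Let $\phi_k=P_k\phi$ be the Littlewood--Paley pieces of $\phi$, and let $Q_j$ localise to modulation $2^j$. Let $c_k=\sum_j2^{-\sigma|j-k|}\|\nabla\phi_j(t_0)\|_{L^2}$ be the frequency envelope of the data, with $\sigma>0$ a small constant.

\begin{theorem}[Small energy theory]\label{small}
Classical data of sufficiently small energy $\mathcal E$ at time $t_0$ give a global smooth wave map, which obeys the following bounds.
\begin{itemize}
\item[(a)] $\|\nabla\phi_k\|_{L^\infty_tL^2_x}+\sup_j2^{j/2}\|Q_j\nabla\phi_k\|_{L^2_{t,x}}\lesssim c_k$.
\item[(b)] For each $k$ there is a matrix function $U_k(t,x)$ with
$$\|U_k^{\mathsf T}U_k-I\|_{L^\infty}+2^{-k}\|\nabla U_k\|_{L^\infty}=o(1)$$
such that $U_k\phi_k$ differs from the free wave with the same data at time $t_0$ by $o(c_k)$ in the energy norm, uniformly in time. Here $o(\cdot)$ refers to $\mathcal E\to0$ and is uniform in $k$.
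\end{itemize}
\end{theorem}

We shall often cut off data as follows. Suppose that on a circle of radius comparable to $1$ we have $\int|\nabla\phi|^2\le A$, and that $\phi$ has oscillation $\omega\ll1$ there. Interpolate linearly to a constant across a collar of width $l$, project to $\N$, and smooth. This replaces the data on either chosen side of the circle by data of energy
\begin{equation}\label{fill}
O(lA+\omega^2/l)
\end{equation}
which are constant beyond the collar.

Part (a) gives $\|\Box\phi\|_{H^{-3/4}(\R^{1+2})}\lesssim\mathcal E^{1/2}$. Combining this with \eqref{fill} and finite speed of propagation, we obtain a constant $\eps_1>0$ with the following property. Suppose a wave map has energy $a\le10\eps_1$ on a disc in some Lorentz frame. Then, for any cutoff $\zeta$ supported in the domain of dependence of the concentric disc of half the radius,
\begin{equation}\label{box}
\|\zeta\Box\phi\|_{H^{-3/4}}\lesssim_\zeta a^{1/2}.
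\end{equation}
We take $\eps_1$ smaller than the energy of every harmonic sphere \cite{SU}.

\begin{lemma}[Linearisation]\label{linear}
Let $\phi_n$ be wave maps on a connected open set, with $e_n=O(a_n)$ in $L^1_\loc$ and $a_n\to0$. Then for suitable $p_n\in\N$ the functions $v_n=(\phi_n-p_n)/\sqrt{a_n}$ converge weakly in $H^1_\loc$ to a solution of $\Box v=0$. Moreover $G_n/a_n\rightharpoonup G[v]+G^d$, where $G^d\ge0$ and $\operatorname{tr}_gG^d=0$. If $Zv_n\to0$ in $L^2_\loc$ for a smooth timelike field $Z$, then $G^d=0$.
\end{lemma}

\begin{proof}
The weak limit exists by Poincar\'e's inequality, and $\Box v_n=O(\sqrt{a_n})$ in $L^1_\loc$. By \eqref{box}, $\Box v_n$ is bounded in $H^{-3/4}_\loc$, while $v_n\to v$ strongly in $H^{3/4}_\loc$. Hence
$$\int\zeta\,\partial^\alpha v_n\cdot\partial_\alpha(v_n-v)=-\int(v_n-v)\cdot(\zeta\Box v_n+\partial^\alpha\zeta\,\partial_\alpha v_n)\to0,$$
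so $G^d$ is traceless. It follows that $G^d$ is bounded by a multiple of $G^d(Z,Z)$ for any timelike $Z$, which gives the last claim.
\end{proof}

\begin{lemma}[Static limits]\label{static}
Let $Z$ be $X$ or a constant unit timelike field. Let $\phi_n$ have locally bounded energy on a flow box of $Z$, and suppose that the limit satisfies $G(Z,Z)=0$. Then
$$T=T[Q]+\sum_jM_j\,Z\otimes Z\,\delta_{\gamma_j}.$$
Here $ZQ=0$, and $Q$ is a smooth harmonic map of the two transverse variables. The sum is locally finite, $M_j\ge\eps_1$, and $\delta_{\gamma_j}$ is proper time on a flow line $\gamma_j$. Away from these lines $\phi_n\to Q$ strongly in $H^1_\loc$.
\end{lemma}

\begin{proof}
Since $G\ge0$, we have $G(Z,\cdot)=0$. So the current $T(Z,\cdot)$ is parallel to $Z$, and it is divergence free by \eqref{bulk}. Thus $T(Z,Z)$ is the product of proper time and a measure on the space of flow lines.

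Near a point whose line has mass less than $\eps_1$, we may use \eqref{box} in the rest frame of $Z$. Let $Q$ be the weak limit of $\phi_n$. The computation in Lemma \ref{linear}, with $v_n=\phi_n$, shows that $G-G[Q]$ is traceless there, and hence zero. So $Q$ is weakly harmonic away from the exceptional lines. Points have zero capacity in the plane, so $Q$ is weakly harmonic everywhere, and it is smooth by H\'elein's theorem \cite{He}. Finally, $T-T[Q]$ is a divergence free measure carried by straight lines, so it has the stated form.
\end{proof}

\section{Limits at a vertex}\label{vertex}

\subsection{Reduction to a vertex}

Suppose that $T_+<\infty$. Call $x_*$ \emph{singular} if the energy in the backward light cone from $(T_+,x_*)$ is at least $\eps_1$ at all times. There are finitely many such points. Near any other point, $\phi$ extends smoothly past $T_+$ by Theorem \ref{small}. This defines $(\phi_0^*,\phi_1^*)$, which has finite energy by Fatou's lemma.

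The energy of $\phi(t)$ outside the singular cones is at most that of $(\phi_0^*,\phi_1^*)$, by the local energy estimate. Together with the pointwise convergence, this shows that
\begin{equation}\label{outside}
\nabla\phi(t)-\Phi\to0\quad\text{in $L^2$ outside the singular cones.}
\end{equation}
Theorem \ref{small} also extends $\phi$ to all points near $(T_+,x_*)$ that are spacelike to it.

After translating, and reversing time if $T_+<\infty$, we are therefore in one of two cases. Let $\Omega=\{t>-r\}$, which is Lorentz invariant.
\begin{itemize}
\item[(B)] $\phi$ is smooth on $\Omega$ near the origin. Its energy on time slices is bounded, and its data at $t=0$ have finite energy.
\item[(G)] $\phi$ is classical for large $t$, and is constant on $r\ge t$.
\end{itemize}
We say that $s$ is \emph{extreme} if it is near $-\infty$ in case (B), or near $+\infty$ in case (G). Let $\Lim$ be the set of weak limits on $\Omega$ of the tensors of $\phi^s(z):=\phi(e^sz)$, as $s$ becomes extreme. This set is compact and invariant under dilation. Its elements are supported in $r\le t$. Indeed, in case (B) the energy in $\{r>t,\ |z|<r_*\}$ tends to zero with $r_*$, in every Lorentz frame, by the local energy estimate.

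\subsection{Conical limits}

Let $X_\eps$ and $\rho_\eps$ be defined like $X$ and $\rho$, but with vertex $(-\eps,0)$. For $T\in\Lim$ put $M_\eps(t)=\int T(\partial_t,X_\eps)\,dx$. By \eqref{cons} and \eqref{bulk},
\begin{equation}\label{morawetz}
M_\eps(t_1)-M_\eps(t_2)=\int_{t_1<t<t_2}\frac{G(X_\eps,X_\eps)}{\rho_\eps}.
\end{equation}
Since $M_\eps(\eps)\lesssim1$, Fatou's lemma gives
\begin{equation}\label{finitebulk}
\int_{r<t}\frac{G(X,X)}\rho\lesssim1.
\end{equation}
Call $T$ \emph{conical} if this integral vanishes. Let $\Con\subset\Lim$ be the compact set of conical limits.

\begin{lemma}\label{conical}
There is $b=b(E)>0$ such that every $T\in\Con$ has the form
$$T=\sum_jM_j\,X\otimes X\,\delta_{\gamma_j}+L\otimes L\ \nu(d\vartheta)\,dt.$$
The sum is finite, $M_j\ge\eps_1$, and the $\gamma_j$ are rays from the origin in $\{y\le b\}$. The last term is carried by the cone $r=t$, and $\nu$ is a finite measure on the circle.
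\end{lemma}

\begin{proof}
Apply Lemma \ref{static} in the open cone. The smooth part is a self-similar wave map of finite energy, and is therefore constant \cite{ST2}. A ray at rapidity $y$ has energy $M_j\cosh y$, which bounds both the number of rays and $y$.

The part of $T$ on $r=t$ is then divergence free by itself. Testing against vector fields that vanish on the cone gives $T(L,\cdot)=0$ there. Since $T(L,L)=G(L,L)$ and $T(L,\uL)=G(\sd,\sd)$, this part is a multiple of $L\otimes L$. Its energy density is independent of $t$ by conservation.
\end{proof}

We call $\sum_jM_j$ the \emph{mass} of $T$, and $\nu$ its \emph{null measure}.

\section{Absence of null concentration}\label{null-sec}

\begin{lemma}[Channel of energy]\label{channel}
For every $\delta>0$ there is $\delta'>0$ with the following property. Let $\psi$ be a classical wave map of energy $\mathcal E\le\delta'$ such that
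\begin{equation}\label{outgoing}
\int_{t=1}\big(1_{|u|>\delta'}|\nabla\psi|^2+|L\psi|^2+|\sd\psi|^2\big)\,dx\le\delta'\mathcal E.
\end{equation}
Then $\int_{u>\delta}|\nabla\psi|^2\,dx\le\delta\mathcal E$ at all times $t\ge1$.
\end{lemma}

\begin{proof}
For $\N=S^2$ this is \cite[Theorem 1.1]{DJKM}. Applying that result to $(\cos\eps w,\sin\eps w,0)$ and using density, we obtain it for real-valued free waves $w$ of any finite energy.

For general $\N$, consider a sequence of solutions with $\delta'\to0$. The data concentrate on a null set, so $\sum_{k\le k_0}c_k^2=o(\mathcal E)$ for each fixed $k_0$. By Theorem \ref{small}(a), the frequencies $k\le k_0$ remain negligible at all times. For a bounded Lipschitz function $f$ we have
$$\sum_{k>k_0}\|[P_k,f]\nabla\psi\|_{L^2}^2\lesssim4^{-k_0}\|\partial_xf\|_{L^\infty}^2\mathcal E.$$
It follows that for each fixed $\delta''>0$,
$$\sum_k\int_{t=1}\big(1_{|u|>\delta''}|\nabla\psi_k|^2+|L\psi_k|^2+|\sd\psi_k|^2\big)\,dx=o(\mathcal E).$$
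The same holds for $U_k\psi_k$, because $\nabla(U_k\psi_k)-U_k\nabla\psi_k=o(c_k)$ in $L^2$.

By Chebyshev's inequality, the scalar components of the $U_k\psi_k$ satisfy \eqref{outgoing} with parameter $\delta''$, apart from a collection of components of total energy $o(\mathcal E)$. Apply the linear result to the rest, and use Theorem \ref{small}(b). This gives
$$\sup_{t\ge1}\sum_k\int_{u>\delta/2}|\nabla\psi_k|^2\,dx=o(\mathcal E).$$
The commutator bound, with $f$ a cutoff in $u$, and Littlewood--Paley orthogonality now give the claim.
\end{proof}

In case (G), the energy in $\{u<R\}$ is non-increasing in $t$. Let $E_\rad$ be its limit as $t\to\infty$ and then $R\to\infty$. In case (B) put $E_\rad=0$.

\begin{proposition}\label{nonull}
The null measure of every $T\in\Con$ has total mass $E_\rad$.
\end{proposition}

\begin{proof}
Let $T$ be the limit along $s_n$, and put $\lambda_n=e^{s_n}$. In case (G), restrict the tensor of $\phi$ to $\{u<R\}$ before rescaling. The flux through $u=R$ is finite, so the limit is conserved and has the form $L\otimes L\,\nu_R\,dt$ with $\nu_R\le\nu$. Let $\nu_\rad=\sup_R\nu_R$, which has total mass $E_\rad$. In case (B) let $\nu_\rad=0$. A Lorentz transformation changes $u$ by a bounded factor inside the cone, so $\nu_\rad$ transforms in the same way as $\nu$. Suppose that $\nu_\rad\ne\nu$.

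\emph{Step 1: choice of frame.} There are $c>0$ and a point of the circle, which we take to be $\vartheta=0$, with two properties. First, it is a Lebesgue point at which $d\nu_\rad/d\nu<1-2c$. Second, $\liminf_{\kappa\to0}\nu([-\kappa,\kappa])/\kappa>0$; this holds $\nu$-almost everywhere. By the second property, for each $A>1$ there are arbitrarily small $\kappa$ with
$$\nu([-A\kappa,A\kappa])\le A^2\nu([-\kappa,\kappa]).$$

Apply the boost for which $\tan(\vartheta'/2)=\kappa^{-1}\tan(\vartheta/2)$. On the arc $|\vartheta'|\le\pi-\frac1{10}$ it multiplies null energy by a factor comparable to $\kappa$. Fix a smooth even bump $f(\vartheta')$, decreasing in $|\vartheta'|$, equal to $1$ on $|\vartheta'|\le\pi/4$ and supported in $|\vartheta'|<\pi/2$. Dropping primes, we have for suitable arbitrarily small $\kappa$
\begin{equation}\label{frame}
\nu\big(|\vartheta|\le\pi-\tfrac1{10}\big)\lesssim\int f\,d\nu\lesssim\kappa,\qquad \int f\,d\nu_\rad\le(1-c)\int f\,d\nu,
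\end{equation}
with $\int f\,d\nu>0$ and with constants independent of $\kappa$. In the new frame, all rays of $T$ meet $t=1$ within distance $\frac1{10}$ of the point $(-1,0)$.

Fix a small $\delta$, and then $\delta'<\delta$ from Lemma \ref{channel}. Then fix $\kappa\ll\delta'$.

\emph{Step 2: cutting.} At $t=1$ the energy of $\phi^{s_n}$ converges to a singular measure, so $\nabla\phi^{s_n}(1)\to0$ in $L^1_\loc$. Hence there is a circle about $(-1,0)$, of radius between $\frac18$ and $\frac14$, on which $\int|\nabla\phi^{s_n}|^2\lesssim1$ and the oscillation $\omega$ tends to zero. Fill in the disc using \eqref{fill} with $l=\omega$. This costs energy $o(1)$.

In case (B), also cut the data off at a radius comparable to $r_*/\lambda_n$. If the fixed number $r_*$ is small, the cost of this and the energy in $2\le r\le r_*/\lambda_n$ are as small as we wish.

Let $\psi$ be the resulting classical wave map. For large $n$ its energy satisfies $\mathcal E\sim\int f\,d\nu\lesssim\kappa$, and \eqref{outgoing} holds. By finite speed of propagation, $\psi=\phi^{s_n}$ on $\{t\ge1,\ |u|\le\frac12,\ x_1\ge0\}$. In case (B) this holds up to time $r_*/(4\lambda_n)$.

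\emph{Step 3: propagation.} By Lemma \ref{channel} and \eqref{outgoing}, the flux of $\psi$ through $\{u=u_0,\ t\ge1\}$ is $O(\delta\mathcal E)$ when $\delta\le|u_0|\le\frac12$. It is $O(\mathcal E)$ for all $u_0$. Therefore
$$\int_{t\ge1,\ |u|\le1/2}|L\psi|^2+|\sd\psi|^2\lesssim\delta\mathcal E.$$
Let $k(u)$ equal $1$ for $|u|\le\frac14$ and vanish for $|u|\ge\frac12$. Apply \eqref{cons} to $f(\vartheta)k(u)\partial_t$. The integrand on the right is $O(|L\psi|^2+|\sd\psi|^2+t^{-1}|\partial_t\psi||\sd\psi|)$. By Cauchy--Schwarz,
$$\int fk\,e[\psi](t)\,dx\ge(1-C\sqrt\delta)\int f\,d\nu-o(1)\qquad\text{for all }t\ge1.$$

In case (B), take $t=r_*/(4\lambda_n)$. The left side is then at most the energy of $\phi$, at a fixed positive time, in a shell of width $\lambda_n$. This tends to zero. In case (G), take $t=\lambda_m/\lambda_n$ and let $m\to\infty$. The limit of the left side is at most $\int f\,d\nu_\rad$. If $\delta$ was small enough, both conclusions contradict \eqref{frame}.
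\end{proof}

The energy of $\phi$ inside the cone is monotone in $t$, so it has a limit. Proposition \ref{nonull} therefore shows that
\begin{equation}\label{Estar}
\text{the rays of every }T\in\Con\text{ have the same total energy }E_*.
\end{equation}

\section{A doubling estimate}\label{doubling-sec}

The next result says that a collection of bubbles cannot hide its field from a distant observer, except up to an error controlled by $X\phi$.

\begin{proposition}\label{doubling}
Let $\phi_n=\phi^{s_n}$ converge to a conical limit. Let $\mathcal O=\{\rho_1<\rho<\rho_2,\ y<4b\}$, and let $\eta_n\to0$ be positive numbers such that
$$\int_{\mathcal O}|X\phi_n|^2+\int_{\mathcal O\cap\{y>3b\}}e_n\le\eta_n^2.$$
Then $\int_Ke_n=O(\eta_n^2)$ for every compact $K\subset\mathcal O$ that misses the rays of the limit.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to a slice.} By the maximal inequality, every subinterval of $(\rho_1,\rho_2)$ contains a point $\rho_n$ such that
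$$\int_{\mathcal O\cap\{|\rho-\rho_n|<l\}}|X\phi_n|^2\lesssim l\eta_n^2\qquad\text{for all }l>0.$$
Let $\mu_n$ be the measure $T_n(X,X)\,dA$ on the hyperboloid $\rho=\rho_n$. We view it in the conformal coordinate $\zeta$ of the Poincar\'e disc. By the local energy estimate, it suffices to bound $\mu_n$ on compact sets that miss the atoms of its limit.

A \emph{blowup} of $\mu_n$ is its image under $\zeta\mapsto(\zeta-\zeta_n)/r_n$, with $r_n$ bounded. Rescale spacetime in the same way. Lemmas \ref{static} and \ref{linear} then give two facts.
\begin{itemize}
\item[(P1)] Every blowup converges to $\frac12|\partial_\zeta Q|^2d\zeta$ plus finitely many atoms of mass at least $\eps_1$, where $Q$ is a harmonic map.
\item[(P2)] If a blowup is locally $O(a_n)$ on a connected open set, where $\eta_n^2\ll a_n\to0$, then there $\mu_n/a_n\rightharpoonup\frac12|\partial_\zeta v|^2d\zeta$ for a harmonic function $v$.
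\end{itemize}
It suffices to prove the following statement.
\begin{itemize}
\item[(D)] Suppose a blowup converges on a disc to a finite sum of atoms. Let $A$ be a closed concentric annulus in the disc surrounding all the atoms. Let $K$ be a compact set inside $A$ that contains no atom. Then $\mu_n(K)\lesssim\mu_n(A)+\eta_n^2$.
\end{itemize}
We induct on the largest mass of an atom, in steps of $\eps_1$. When there are no atoms, only Step 4 below is needed.

\emph{Step 2: three annuli.} Given centres $\zeta_n$, let $f_n(r)=\mu_n(r\le|\zeta-\zeta_n|<2r)$. Let $B$ be an odd power of $2$. We claim that there is $\eps(B)>0$ such that, for large $n$,
\begin{equation}\label{three}
f_n(2r)\le\frac{f_n(r)}B,\quad \frac{\eta_n^2}{\eps(B)}\le f_n(r)\le\eps(B)\quad\Longrightarrow\quad f_n(r/2)\ge Bf_n(r).
\end{equation}
Otherwise we normalise by $f_n(r)$ and apply (P2). We obtain a harmonic function whose energies on three consecutive dyadic annuli satisfy $E_{-1}\le B$, $E_0=1$ and $E_1\le1/B$. Expanding in Fourier series, we have $E_j=\sum_{k\in\mathbf Z}\alpha_k4^{kj}$ with $\alpha_k\ge0$. Since $B$ is not a power of $4$, this gives $B^{-1}E_{-1}+BE_1>2E_0$, a contradiction.

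\emph{Step 3: one atom.} Consider an atom of mass $M$ in (D). Let $\zeta_n$ be the centre of a smallest disc near it that has $\mu_n$-mass $\eps_1/2$. We claim that for each small fixed $\kappa$,
\begin{equation}\label{local}
f_n(\kappa)\lesssim f_n(2\kappa)+\eta_n^2.
\end{equation}
Suppose instead that the right side is $o(f_n(\kappa))$. For every $B$ we may then iterate \eqref{three} inwards. Thus $f_n$ grows by a factor $B$ at each dyadic step, until it exceeds $\eps(B)$.

Let $r_n$ be the first dyadic radius at which $f_n$ exceeds $\eps(2)$. Then $r_n\to0$, and $f_n(2^ir_n)\le2^{1-i}\eps(2)$ for $1\le i$ with $2^ir_n\le\kappa$. Consequently the harmonic map $Q$ in the blowup at scale $r_n$ has energies on dyadic annuli that decay faster than any power. A harmonic sphere extends smoothly to infinity \cite{SU}, and its differential vanishes there to finite order \cite{HW}. Hence $Q$ is constant.

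This blowup therefore converges to a sum of atoms, one of which lies in $1\le|\zeta|\le2$. The smallest disc then has radius $o(r_n)$, so there is another atom at the origin. Thus each atom has mass at most $M-\eps_1$, and (D) applies to this blowup. For a large fixed $i$ it gives
$$f_n(2^ir_n)\lesssim f_n(2^{i+1}r_n)+\eta_n^2.$$
On the other hand $f_n(2^ir_n)\to0$, since there is no atom that far out. The iteration of \eqref{three} therefore reaches the radius $2^ir_n$ for every $B$. This shows that the right side above is $o(f_n(2^ir_n))$, a contradiction. So \eqref{local} holds.

\emph{Step 4: conclusion.} Take $\kappa$ much smaller than the distances between $K$, $A$ and the individual atoms. Let $V$ be the disc bounded by the outer circle of $A$, with the discs of radius $2\kappa$ about the centres from Step 3 removed. Put $a_n=\mu_n(V)$, so that $a_n\to0$.

If (D) fails, then $\mu_n(A)+\eta_n^2=o(a_n)$. By \eqref{local}, the bound $O(a_n)$ persists when the removed discs are shrunk to radius $\kappa$. By (P2), $\mu_n/a_n$ converges on this larger region to the energy density of a harmonic function. That function is constant on $A$, hence constant everywhere. So $\mu_n(V\setminus A)=o(a_n)$, which contradicts the definition of $a_n$.
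\end{proof}

The proposition holds for arbitrary sequences. A diagonal argument therefore makes its constant uniform over all conical limits whose rays stay at a fixed distance from $K$.

\section{Integrated decay between the particles}\label{decay-sec}

\subsection{The quantities involved}

Fix a smooth $\chi$ which is positive on $(-1,1)$, vanishes elsewhere, and has integral $1$. Put $\chi_s=\chi(\log t-s)$. Let $\theta(y)$ be a decreasing cutoff which equals $1$ for $y\le3b$ and $0$ for $y\ge4b$. With $\alpha=e^{4b}$, choose a smooth $h(y)$ such that
$$h=1\ \text{ for }y\le4b,\qquad -h<h'\le0,\qquad h=\frac{2\alpha}{1+e^y}\ \text{ for large }y.$$
Define
\begin{align*}
\ee&=|u/t|^{-1/2}|L\phi|^2+|\sd\phi|^2+|u/t|\,|\uL\phi|^2,\\
\beta(s)&=\int_{r<t}\chi_s\frac{h^2|X\phi|^2}\rho,\qquad m(s)=\beta(s)+\int_{r<t,\ y\ge3b}\chi_s\frac\ee t,\qquad F(s)=\int_{t\le r\le3t}\chi_s\frac\ee t.
\end{align*}
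These are spacetime integrals, and they are scale invariant. For non-extreme $s$ we set $m=1$ and $F=0$.

The flux through each cone $u=\mathrm{const}$ is bounded, so the singular weight in $\ee$ is uniformly integrable. Thus $m$ is bounded, and $m(s_n)\to0$ whenever $\phi^{s_n}$ has a conical limit. Conversely, the limit is conical if $m\to0$ locally uniformly around $s_n$.

We also have
\begin{equation}\label{Ffinite}
\int F(s)\,ds<\infty.
\end{equation}
In case (G), $F=0$. In case (B), let $E_i$ be the energy of the data at $t=0$ on $r\sim2^i$. By the local energy estimate, the region $t\sim2^k$, $-u\sim2^{k-j}$ contributes $O(2^{-j/2}\sum_{k-j-C\le i\le k+C}E_i)$. This is summable in $k$ and $j\ge0$.

Our multiplier is $Y=hX$ inside the cone. Near the cone this equals $2\alpha S/(\rho+t+r)$, which tends to $\alpha L$. Outside the cone, let $Y$ be $\alpha L$ times a function of $r/t$ which equals $1$ near the cone and vanishes for $r\ge2t$. Put
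$$\mathcal M(s)=\int\chi_s\frac{T(\partial_t,Y)}t,\qquad \mathcal I(s)=\int\chi_s\frac{\theta e}t.$$
For a conical limit, $\mathcal M$ is the mass and $\mathcal I=E_*$. By \eqref{cons},
$$-\mathcal M'=\mathcal B:=\int\chi_s\,T\cdot DY,\qquad -\mathcal I'=\mathcal R:=\int\chi_s\,T\cdot D(\theta\partial_t).$$

Inside the cone, $T\cdot DY=\rho^{-3}(h|S\phi|^2+h'S\phi\cdot\partial_y\phi)$. Using $S-\partial_y=u\uL$, we may write this as
\begin{equation}\label{pos}
\begin{gathered}
T\cdot DY=P-w\Lag,\qquad w=\frac{|h'|}{2\rho},\\
P=\rho^{-3}\Big((h-|h'|)|S\phi|^2+\tfrac12|h'|\big(u^2|\uL\phi|^2+\rho^2|\sd\phi|^2\big)\Big).
\end{gathered}
\end{equation}
The form $P$ is non-negative. It controls $|X\phi|^2$ on compact subsets of the open cone. For $t\sim1$ and close to the cone, we have $P\sim\ee$ and $w=\frac\alpha{2r}+O(u^{1/2})$. Just outside the cone, \eqref{bulk} gives $T\cdot DY=O(\ee)-\frac\alpha{2r}\Lag$. The coefficient of $\Lag$ is therefore continuous across the cone, which will be essential.

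\subsection{Linearisation across the cone}

The density $\ee$ gives no control of the energy carried by the cone itself. Nevertheless it is enough to linearise. Let $\mathcal A$ be the set of points with $\frac18<t<8$ and $r<3t$ that lie outside $\{y\le3b\}$.

\begin{lemma}\label{nearcone}
Let $\phi_n$ be wave maps of bounded energy, with $\int_{\mathcal A}\ee_n\le a_n\to0$. Then there are $p_n\in\N$ such that $v_n=(\phi_n-p_n)/\sqrt{a_n}$ converges in $L^2(\mathcal A)$ to a distributional solution of $\Box v=0$. Moreover, for $\zeta\in C_c^\infty(\mathcal A)$,
\begin{equation}\label{equi}
\frac1{a_n}\int\zeta\Lag[\phi_n]\to\frac12\int\Box\zeta\,|v|^2.
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $n$.

\emph{Step 1: compactness.} By Cauchy--Schwarz and the energy bound, $\int|u|^{1/2}|\uL\phi|^2\lesssim a^{1/2}$. Hence, by \eqref{nullform},
\begin{equation}\label{34}
\|\Box\phi\|_{L^1(\mathcal A)}\lesssim\int_{\mathcal A}|L\phi||\uL\phi|+|\sd\phi|^2\lesssim a^{3/4}.
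\end{equation}
The weighted Poincar\'e inequality shows that on each side of the cone, $\phi$ is within $O(a^{1/2})$ in $L^2$ of a point of $\N$. The normalised differences are precompact in $L^2$. Indeed, they are bounded in $H^1$ away from the cone, and their squared $L^2$ norm on $|u|<l$ is $O(l\log(1/l))$.

The two points of $\N$ differ by $O(a^{1/2})$. Otherwise, dividing by their distance and using \eqref{34}, we would find that $1_{r<t}$ solves the wave equation, which is false. So $v_n$ converges in $L^2$, and $\Box v=0$ by \eqref{34}.

\emph{Step 2: $\Box\phi$ is bounded in $H^{-3/4}_\loc(\mathcal A)$.} Away from the cone this follows from \eqref{box}. The limit of the unnormalised tensors has the form $L\otimes L$ times a measure on the cone, whose mass per unit time is bounded.

Fix a point of the cone, and choose a frame whose unit time vector $Z$ satisfies $g(Z,L)=-\kappa$ at that point. A ball of small radius $l$ in this frame has extent $O(l/\kappa)$ in $t$. So $T(Z,Z)$ gives it mass $O(\kappa^2\cdot l/\kappa)$. Hence some central slice of the ball has energy $O(\kappa)$. If $\kappa$ is small, \eqref{box} applies.

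\emph{Step 3: the amplitude is small.} Apply \eqref{cons} to $L$ multiplied by a cutoff. By \eqref{bulk} and \eqref{34},
$$\sup_t\int|L\phi|^2+|\sd\phi|^2\,dx\lesssim a^{3/4}$$
locally in $\mathcal A$. Let $f$ be $\phi-p$ multiplied by a cutoff. Integrating along $L$ gives $\sup_t\|f\|_{L^2_x}\lesssim a^{1/2}$. For $2<q<\infty$, the anisotropic Gagliardo--Nirenberg inequality in $(r,\vartheta)$ now gives
$$\|f\|_{L^q_x}\lesssim_q\|f\|_{L^2_x}^{2/q}\big(\|\partial_rf\|_{L^2_x}\|\partial_\vartheta f\|_{L^2_x}\big)^{\frac12-\frac1q}\lesssim a^{3/16}$$
uniformly in $t$. Since $\frac3{16}>\frac16$, the set where $|\phi-p|>a^{1/6}$ has locally measure $O(a^k)$ for every $k$.

\emph{Step 4: conclusion.} We have
$$\int\zeta\Lag=\frac12\int\Box\zeta\,|\phi-p|^2-\int\zeta\,(\phi-p)\cdot\Box\phi.$$
In the last term we may replace $\phi-p$ by its normal component at $\phi$, which is $O(|\phi-p|^2)$. Split this smoothly as $g_1+g_2$, where $|g_1|\lesssim a^{1/3}$ and $g_2$ is supported in $|\phi-p|>a^{1/6}$.

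By \eqref{34}, the contribution of $g_1$ is $O(a^{13/12})$. The function $\zeta g_2$ is bounded in $H^1$ and is $O(a^k)$ in $L^2$ for every $k$. So it is $O(a^2)$ in $H^{3/4}$, and Step 2 shows that its contribution is $O(a^2)$. This proves \eqref{equi}.
\end{proof}

As before, a diagonal argument shows that the bound $\|\phi_n-p_n\|_{L^2(\mathcal A)}^2\lesssim a_n$ holds with a uniform constant.

\subsection{The main estimate}

For a function $f$ of $s$, write
$$f^*(s)=\int e^{-|s-s'|/8}f(s')\,ds',\qquad \tilde f(s)=\int e^{-|s-s'|/10}f(s')\,ds',$$
and put $\mathfrak a=\tilde m+\tilde F$.

\begin{proposition}[Integrated decay]\label{integrated}
There are positive constants $C_1$, $C_2$, $C$, $\Lambda$, $\eps$ with the following property. Let $\Psi=C_1\mathcal M+C_2\mathcal I$, and let $\overline\Psi(s)$ be its average over $[s-\Lambda,s+\Lambda]$. Suppose that $s_0<s_1$ are sufficiently extreme, and that $m\le\eps$ on $[s_0-1/\eps,s_1+1/\eps]$. Then
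$$\frac12\int_{s_0}^{s_1}m\le\overline\Psi(s_0)-\overline\Psi(s_1)+C\Big(\int_{s_0}^{s_1}F+\mathfrak a(s_0)+\mathfrak a(s_1)\Big).$$
\end{proposition}

\begin{proof}
We shall find $C_0,C_1,C_2$ with the following property. For every $\Lambda\ge10$ there are $\eps$ and $C_\Lambda$ such that
\begin{multline}\label{window}
\int_{s-\Lambda}^{s+\Lambda}m\le\Psi(s-\Lambda)-\Psi(s+\Lambda)\\
+C_0\big(m^*(s-\Lambda)+m^*(s+\Lambda)\big)+\mathfrak a(s)+C_\Lambda\tilde F(s)
\end{multline}
whenever $s$ is sufficiently extreme and $m\le\eps$ on $[s-1/\eps,s+1/\eps]$. The proposition follows by integrating over $s\in[s_0,s_1]$ and dividing by $2\Lambda$. The terms $m^*$ and $\mathfrak a$ contribute $O(\Lambda^{-1}\int m)$ apart from admissible terms, and this is absorbed when $\Lambda$ is large.

Fix $\Lambda$. Suppose that \eqref{window} fails along a sequence $s_n$, with $\eps\to0$ and $C_\Lambda\to\infty$. Translate $s_n$ to $0$, and let $a_n=\mathfrak a(s_n)$, so that $a_n\to0$. The maps $\phi^{s_n}$ have a conical limit.

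\emph{Step 1: the linear limit.} Divide all quadratic quantities by $a_n$, and denote their weak limits by a superscript $\infty$. By Lemmas \ref{linear} and \ref{nearcone}, the normalised maps converge to a function $v$. It solves $\Box v=0$ in $\{t>0,\ r<3t\}$ away from the rays, and in particular across the cone. Here Proposition \ref{doubling} supplies the bounds needed in $y\le3b$.

The normalised values of $\mathcal B$ and $\mathcal R$ are locally bounded, by \eqref{pos} and \eqref{equi}. So the failure of \eqref{window} forces $\tilde F(s_n)=o(a_n)$. Thus $v$ is constant outside the cone, and we normalise it to vanish there. We also have $\int e^{-|s|/10}m^\infty\,ds\le1$.

Write $m^\infty=m[v]+d$, where $d\ge0$ is the defect. We claim that
\begin{equation}\label{defect}
\mathcal B^\infty\ge\mathcal B[v]+cd,\qquad |\mathcal R^\infty-\mathcal R[v]|\lesssim d.
\end{equation}
Consider first the term $w\Lag$ in \eqref{pos}. Its part with the smooth coefficient $\frac\alpha{2r}$ near the cone converges by \eqref{equi}. The rest converges away from the cone by Lemma \ref{linear}, and is uniformly integrable near the cone because $|u|^{1/2}|\Lag|\lesssim|u|^{1/4}\ee$. So this term has no defect. (Step 2 shows that $\Lag[v]$ is locally integrable across the cone and equal to $\frac12\Box|v|^2$.)

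Next, the defect of $P$ controls $d$. Near the cone this is because $P\sim\ee$. In $y<3b$ the two densities coincide. Elsewhere it holds because $G^d$ is traceless, and hence bounded by $G^d(X,X)$. This proves the first bound in \eqref{defect}. The second is clear, since $\mathcal R$ involves only the region $3b\le y\le4b$.

Put $I=[-\Lambda,\Lambda]$ and $J=(m^\infty)^*(-\Lambda)+(m^\infty)^*(\Lambda)$. We will show, with constants independent of $\Lambda$ and of the sequence, that
\begin{equation}\label{goal}
\int_Im^\infty\le\int_I\big(C_1\mathcal B^\infty+C_2\mathcal R^\infty\big)+C_0J.
\end{equation}
By Fatou's lemma, this contradicts the failure of \eqref{window}, thanks to the extra term $\mathfrak a(s)$ there.

\emph{Step 2: $v$ is a retarded solution.} Let
$$\omega(s)=\int_{3b\le y\le4b}\chi_s\,\frac{|\nabla v|^2+t^{-2}|v|^2}t.$$
By the remark after Lemma \ref{nearcone}, $\omega(s)\lesssim\int_{|s'-s|\le C}m^\infty$.

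The function $V=(1-\theta)v$ solves $\Box V=f$, where $f$ is supported in $3b\le y\le4b$ and has scale-invariant $L^2$ norm controlled by $\omega^{1/2}$. The growth bound on $m^\infty$ gives $\int_{t<\lambda}|V|\lesssim\lambda^{3-1/20}$ as $\lambda\to0$. So $V$, extended by zero, solves $\Box V=f$ on all of $\R^{1+2}$. Hence it is the retarded solution.

Suppose for a moment that $f$ is supported in $1\le t\le2$ and has unit $L^2$ norm. The retarded solution then has bounded energy and bounded fluxes, and it is supported in $u\ge c$. By Poisson's formula its gradient is $O(t^{-1/2}u^{-3/2})$ for $u\ge C$. Define the stronger density
$$\ee^\sharp=|u/t|^{-1/2}\big(|LV|^2+|\sd V|^2\big)+|u/t|^{1/2}|\uL V|^2.$$
Use the energy and flux bounds for $u\le t^{1/2}$, and the pointwise bound for $u\ge t^{1/2}$. This gives $\int\chi_s\ee^\sharp/t\lesssim e^{-s/4}$.

For general $f$, decompose dyadically in $t$ and use Cauchy--Schwarz. We obtain
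\begin{equation}\label{sharp}
\int\chi_s\frac{\ee^\sharp}t\lesssim\int e^{-|s-s'|/5}\omega(s')\,ds'.
\end{equation}
The same argument shows that $V$ is a limit, in these norms, of smooth functions which are supported in the open cone and solve the wave equation in $y>4b$. In particular $V$ obeys Hardy's inequality
\begin{equation}\label{hardy}
\int\chi_s|u/t|^{-3/2}\frac{|V|^2}{t^3}\lesssim\int\chi_s\frac{\ee^\sharp}t.
\end{equation}

\emph{Step 3: positivity.} By \eqref{bulk}, $T\cdot DY=|Xv|^2/\rho+T\cdot D(Y-X)$. The field $Y-X$ is supported in $y\ge4b$, where $v=V$. For the smooth approximants we may apply \eqref{cons} to $Y-X$, with no flux through the cone. The boundary terms at $s=\pm\Lambda$ are bounded by $\int\chi_{\pm\Lambda}\ee^\sharp/t$, which is $O(J)$ by \eqref{sharp}. Passing to the limit with Fatou's lemma, and using \eqref{defect}, we find
\begin{equation}\label{step3}
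\int_I\big(\beta[v]+d\big)\lesssim\int_I\mathcal B^\infty+CJ.
\end{equation}

\emph{Step 4: self-similar fields radiate.} We claim that for every $\kappa>0$ there are constants $A,A'$, independent of $v$ and $s$, such that
\begin{equation}\label{step4}
\omega\le A\,\mathcal R[v]+A'\beta[v]^*+\kappa\,(m^\infty)^*.
\end{equation}
If not, take counterexamples $v^k$ with $A=k$ and $A'=k^2$. Normalise them so that $s=0$ and $(m^\infty)^*(0)=1$. Then
$$\omega(0)\ge\kappa+k\mathcal R(0),\qquad \beta^*(0)\to0,\qquad \limsup\mathcal R(0)\le0.$$

By the uniform form of Proposition \ref{doubling}, the $v^k$ are bounded in $H^1_\loc$ on $y>2b$. Since $Xv^k\to0$, the argument of Lemma \ref{linear} shows that they converge strongly there. The limit $v$ is independent of $\rho$. It is therefore harmonic in the variables $(\xi,\vartheta)$, where $\xi=\log\tanh(y/2)<0$. By \eqref{sharp} and \eqref{hardy}, each of its Fourier modes vanishes at $\xi=0$. Hence
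$$v=N_0\xi+\sum_{l\ne0}N_l\frac{\sinh l\xi}le^{il\vartheta}.$$
Since $\partial_t=\cosh y\,X-\rho^{-1}\sinh y\,\partial_y$, a direct computation gives
\begin{equation}\label{radiates}
\mathcal R[v]=\frac12\int_0^{2\pi}\big(|\partial_\xi v|^2-|\partial_\vartheta v|^2\big)\,d\vartheta=\pi\sum_l|N_l|^2.
\end{equation}
As $\mathcal R[v]\le0$, we conclude that $v=0$. So $\omega(0)\to0$ along the sequence.

To turn this into a contradiction we must also dispose of the term $k\mathcal R(0)$, which may be negative. We do so by choosing the constants in the correct order. Fix $A$ so large that every self-similar limit as above, with the same normalisation, satisfies $\omega\le A\mathcal R+\kappa/2$. This is possible because these limits form a compact family on $3b\le y\le4b$, on which $\mathcal R\ge0$ by \eqref{radiates}, and $\mathcal R=0$ only for $v=0$. Now keep $A$ fixed and let only $A'\to\infty$. Counterexamples again have $\beta^*(0)\to0$ and converge strongly to a member of this family. That member satisfies $\omega\ge A\mathcal R+\kappa$, contrary to the choice of $A$. This proves \eqref{step4}.

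\emph{Step 5: conclusion.} By \eqref{sharp} we have $m^\infty\lesssim d+\beta[v]+\omega^*$. Integrate this over $I$. Then use \eqref{step4} with $\kappa$ small, together with \eqref{defect}. We obtain
$$\int_Im^\infty\le C\int_I\big(\beta[v]+d\big)+C_2\int_I\mathcal R^\infty+CJ.$$
Combining this with \eqref{step3} gives \eqref{goal}.
\end{proof}

\section{Proof of Theorem \ref{main1}}\label{proof1}

\subsection{All limits are conical}

Let $\eps$ be as in Proposition \ref{integrated}. Call $s$ \emph{bad} if $m(s)>\eps$. We show that sufficiently extreme $s$ are not bad.

The limits along bad scales form a compact subset of $\Lim\setminus\Con$. Hence there are $c>0$ and a compact subset $K$ of the open cone such that every such limit satisfies
\begin{equation}\label{drop}
\int_K\frac{G(X,X)}\rho\ge c.
\end{equation}

Fix a metric for weak convergence. Call $s$ \emph{$\delta$-regular} if the tensor of $\phi^s$ is within $\delta$ of $\Con$. By \eqref{finitebulk}, every $T\in\Lim$ has dilates that approach $\Con$. By compactness, we can therefore choose a sequence of extreme $\delta$-regular scales whose gaps lie between $1$ and some $l(\delta)$.

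In what follows, $o(1)$ denotes a quantity that is small once $\delta$ is small and the scales are sufficiently extreme. At a $\delta$-regular scale we have $\mathfrak a=o(1)$, and there are no bad scales within any prescribed distance. By \eqref{Estar} we also have $\overline\Psi=C_1\mathcal M+C_2E_*+o(1)$ there.

Let $s<s'$ be two of the chosen scales. If there is no bad scale between them, then Proposition \ref{integrated} and \eqref{Ffinite} give
\begin{equation}\label{almost}
\mathcal M(s')\le\mathcal M(s)+o(1),
\end{equation}
however large $s'-s$ is.

Suppose next that $s,s'$ are consecutive and enclose a bad scale. Since $s'-s\le l(\delta)$, we may pass to a limit $T\in\Lim$ and apply \eqref{morawetz} with a small fixed parameter $\eps'$. The null part of a conical limit contributes $O(\sqrt{\eps'})$ to $M_{\eps'}(1)$. Hence
$$M_{\eps'}(1)\le\mathcal M(s)+O(\sqrt{\eps'})+o(1).$$
Keeping only the region $y\le4b$, we also have
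$$M_{\eps'}(e^{s'-s})\ge\mathcal M(s')-O(\eps')-o(1).$$
Choose $\eps'$ small and then $\delta$ small. By \eqref{drop} we obtain $\mathcal M(s')\le\mathcal M(s)-c/2$.

Each gap containing a bad scale thus lowers $\mathcal M$ by $c/2$. By \eqref{almost}, each maximal run of other gaps raises it by at most $c/4$. Since $\mathcal M$ is bounded, only finitely many gaps contain a bad scale.

Proposition \ref{integrated} now applies on a half-line of scales, and yields
\begin{equation}\label{summable}
\int m(s)\,ds<\infty\qquad\text{over the extreme }s.
\end{equation}
In particular $\Lim=\Con$. So \eqref{almost} holds for all extreme $s<s'$, and $\mathcal M(s)$ converges. Thus all limits have the same mass.

\subsection{The rays are unique}

Fix $T\in\Con$, with rays of masses $M_j$ and velocities $\ell_j$. Choose small disjoint discs $D_j$ about the $\ell_j$, inside the region $y<2b$. Let $f_j(x/t)$ be cutoffs supported in $D_j$ and equal to $1$ on $\frac12D_j$. Define the energy-momentum vectors
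$$P_j(s)=\int\chi_sf_j\frac{T[\phi](\partial_t,\cdot)}t.$$
Let $D(s)$ be the weak distance, at time $1$, between the measure $\theta e\,dx$ for $\phi^s$ and the corresponding measure for $T$. It is continuous in $s$, and it tends to zero along a sequence.

Rays have mass at least $\eps_1$. So if $D_0$ is small, every limit along scales with $D(s)\le D_0$ has all its rays in the discs $\frac14D_j$. At such scales, \eqref{cons} and Proposition \ref{doubling} give $|P_j'(s)|\lesssim\int_{|s'-s|\le C}m$.

Suppose that $D(s)$ does not tend to zero. For small $D_0$ there are then arbitrarily extreme intervals on which $D\le D_0$, with $D\to0$ at one endpoint and $D=D_0$ at the other. Let $T'$ be a limit along the latter endpoints. By \eqref{summable}, its rays in $D_j$ have total energy-momentum $M_j\gamma_{\ell_j}(1,\ell_j)$.

By the reversed triangle inequality, the masses of these rays sum to at most $M_j$. Equality holds only if there is a single ray, with velocity $\ell_j$. But $T$ and $T'$ have the same mass, so equality holds for every $j$. Hence $T'$ has the same rays as $T$, which contradicts $D=D_0$.

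Thus in the region $r\le t\tanh(3b)$, the rescaled energy and momentum converge to fixed point masses. We may choose $R(t)=o(\tau)$ so that the discs $B_j(t)$ capture them. In case (B), Proposition \ref{nonull} shows that the rest of the cone carries no energy in the limit. Together with \eqref{outside}, this proves Theorem \ref{main1} when $T_+<\infty$.

\subsection{The free wave}

We now consider case (G). Put $\gamma=\tanh(2b)$. By Proposition \ref{nonull}, the energy in $r\ge\gamma t$ tends to $E_\rad$. Hence
\begin{equation}\label{tight}
\lim_{R\to\infty}\limsup_{t\to\infty}\int_{\gamma t\le r\le t-R}e\,dx=0.
\end{equation}
At a large time $\lambda$, use \eqref{fill} to fill in a disc of radius between $\gamma\lambda$ and $\lambda\tanh(3b)$, at cost $o(1)$. Let $\psi^\lambda$ be the resulting classical wave map. It has energy $E_\rad+o(1)$, and it agrees with $\phi$ on $\{t\ge\lambda,\ u\le c\lambda\}$.

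\begin{lemma}
For large $\lambda$, the map $\psi^\lambda$ is global and converges to a free wave in the energy norm.
\end{lemma}

\begin{proof}
Rescale so that $\lambda=1$. The identity \eqref{morawetz} holds for $\psi^\lambda$, and $M_\eps(1)=O(\sqrt\eps)+o(1)$. So for suitable $\eps$ and large $\lambda$, we have $M_\eps(t)<\eps_1$ throughout the evolution. A Lorentz transformed harmonic sphere $Q$ would contribute at least $E(Q)\ge\eps_1$ to $M_\eps$. Hence none can be extracted from $\psi^\lambda$ by rescaling.

We now use the theory of Sterbenz and Tataru. By \cite[Theorems 1.3 and 1.5]{ST2}, a solution from which no harmonic sphere can be extracted is global, and its energy dispersion $\sup_k\|\psi_k^\lambda(t)\|_{L^\infty}$ is as small as we wish for large $t$. By \cite[Theorem 4.1]{ST1}, an energy dispersed solution obeys the frequency envelope of its data in their solution space $S$. Our data are classical, so $\|\psi_k^\lambda\|_S\lesssim_\lambda2^{-\sigma|k|}$ for some $\sigma>0$.

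This bound is summable in $k$. The Moser, bilinear and trilinear estimates of \cite[Proposition 2.3]{ST1} therefore place $\Box\psi^\lambda$ in their forcing space $N$. The norm of that space satisfies $\sum_i\|f\|_{N[I_i]}^2\lesssim\|f\|_N^2$ for disjoint time intervals $I_i$ \cite[\S5]{ST1}. Together with the energy estimate, this shows that the free evolutions of the data $(\psi^\lambda,\partial_t\psi^\lambda)(t)$ are Cauchy in energy as $t\to\infty$.
\end{proof}

Let $\phi_L^\lambda$ be this free wave. The part of the energy of $\psi^\lambda$ in $u\le c\lambda$ tends to $E_\rad-o(1)$ as $t\to\infty$. With \eqref{tight}, this gives
$$\lim_{\lambda\to\infty}\limsup_{t\to\infty}\big\|1_{r\ge\gamma t}\nabla\phi(t)-\nabla\phi_L^\lambda(t)\big\|_{L^2}=0.$$
So the $\phi_L^\lambda$ are Cauchy in energy, and their limit $\phi_L$ is the required free wave. This completes the proof of Theorem \ref{main1}.

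\section{Proof of Theorem \ref{main2}}\label{proof2}

\subsection{The good times}

Let $K(t)=\int_{y\le4b}|X\phi|^2\,dx$, summed over the singular points if $T_+<\infty$. By \eqref{summable}, $\int K\,dt/\tau<\infty$. Define
$$K^\sharp(t)=\sup_{l\le\tau/4}\frac1l\int_{t-l}^{t+l}K.$$
Let $I_k$ be the set of times with $k\le|\log\tau|<k+1$. Let $\kappa_k$ be the integral of $K\,dt/\tau$ over $I_{k-1}\cup I_k\cup I_{k+1}$.

Choose $A_k\to\infty$ such that $\sum A_k\kappa_k<\infty$. Then $kA_k\kappa_k\to0$ along a set of integers of density one. For these $k$, put in $\mathcal G$ the times $t\in I_k$ with $K^\sharp(t)\le A_k\kappa_k$. By the maximal inequality, this omits a fraction $O(1/A_k)$ of $I_k$. So $\mathcal G$ has logarithmic density one. For $t_n\to T_+$ in $\mathcal G$ we have
\begin{equation}\label{eta}
\eta_n^2:=K^\sharp(t_n)=o\big(1/|\log\tau_n|\big).
\end{equation}

\subsection{An estimate on necks}

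Fix an even cutoff $\zeta\ge0$ which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. In any given Lorentz frame, put
$$\mu(l)=\frac1{l^3}\int\zeta(t/l)\zeta(r/l)\,r^2e,\qquad k(l)=\frac1l\int_{|t|,r\le l}|\partial_t\phi|^2.$$

\begin{lemma}\label{neck}
There are constants $B>1$, $C$ and $\eps_2>0$ such that every wave map with $\mu(Bl)\le\eps_2$ satisfies
$$\mu(l)\le\tfrac14\big(\mu(l/B)+\mu(Bl)\big)+Ck(2Bl).$$
\end{lemma}

\begin{proof}
Fix a large $B$, and suppose that the claim fails with $l=1$. We obtain wave maps with
$$a_n:=\mu_n(1)\to0,\qquad \mu_n(1/B)+\mu_n(B)\le4a_n,\qquad k_n(2B)=o(a_n).$$
Apply Lemma \ref{linear} on $\{|t|<B,\ 0<r<B\}$. The normalised maps converge strongly to a time-independent harmonic function $v$ with $r\nabla v\in L^2$. Hence $v=v_0+q\log r$, where $q\in\R^d$ and $v_0$ is harmonic on the whole disc.

Test the conservation law against $\zeta(t)\zeta(r)r\partial_r$, using \eqref{bulk}. The terms in which no derivative falls on $\zeta(r)$ are bounded by $|\partial_t\phi|^2+r|\partial_t\phi||\nabla\phi|$, and so contribute $o(a_n)$. The remaining term, divided by $a_n$, converges to a non-zero multiple of
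$$r^2\int_0^{2\pi}\big(|\partial_rv|^2-|\sd v|^2\big)\,d\vartheta=2\pi|q|^2.$$
So $q=0$.

The measures $r^2e_n/a_n$ therefore converge to $\frac12r^2|\nabla v_0|^2$ plus a measure on the axis $r=0$. Testing against $r^2\partial_t$ times a cutoff shows in the same way that the limit is independent of $t$. The contribution of the axis to $\mu(1)$ is thus $B^{-2}$ times its contribution to $\mu(1/B)$. By interior estimates, the contribution of $v_0$ is $O(B^{-2})$ times its contribution to $\mu(B)$. Hence $1\lesssim B^{-2}$, which is false for large $B$.
\end{proof}

\subsection{Extraction of the spheres}

Rescale so that $\tau_n=1$, and let $\Sigma$ be the time slice under study. By Theorem \ref{main1}, it suffices to work near one ray. We extract spheres by induction on the mass $M$ of a line in a limit of the form in Lemma \ref{static}. The induction proceeds in steps of $\eps_1$, and starts with the ray itself.

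Let $z_n\in\Sigma$ be the centre of a smallest disc near the line that carries energy $\eps_1/2$. Let $l_n$ be its radius. Pass to the rest frame of $X(z_n)$, with origin at $z_n$. Since $|X-X(z_n)|\lesssim|z-z_n|$, the definition of $K^\sharp$ gives
\begin{equation}\label{kbound}
k_n(l)\lesssim\eta_n^2+l^2
\end{equation}
for all small $l$. This bound only improves under the rescalings made below.

Near the line, the limit consists of the line and a smooth map. So $\limsup_n\mu_n(l)=O(l^2)$ for small fixed $l$. Fix a small $l_0$, and let $r_n$ be the largest $l\le l_0$ with $\mu_n(l)=\eps_2$.

Such a radius exists. Otherwise Lemma \ref{neck}, \eqref{kbound} and the discrete maximum principle would give $\mu_n(Al_n)\to0$ for every fixed $A$. The limit at scale $l_n$ would then be carried by the axis. By Lemma \ref{static} it would have mass zero or at least $\eps_1$, which contradicts the choice of the disc. Clearly $r_n\to0$.

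Apply Lemma \ref{neck} at the radii $B^jr_n\le l_0$, where $0\le j\le J_n$. The discrete maximum principle and summation give, for each fixed $j_0$,
\begin{align}
\sup_{j_0\le j\le J_n}\mu_n(B^jr_n)&\lesssim2^{-j_0}+O(l_0^2)+o(1),\label{necksup}\\
\sum_{j_0\le j\le J_n}\mu_n(B^jr_n)&\lesssim2^{-j_0}+O(l_0^2)+J_n\eta_n^2+o(1).\label{necksum}
\end{align}
By the local energy estimate, these bounds control the energy on the dyadic annuli of $\Sigma$ about $z_n$, with radii between a multiple of $B^{j_0}r_n$ and a multiple of $l_0$. We call this region the neck.

Now rescale by $r_n$. By \eqref{kbound} and Lemma \ref{static}, the limit on $\R^{1+2}$ consists of a harmonic map $Q$ and finitely many parallel lines. Its total mass is at most $M$, and it has $\mu(1)=\eps_2$.

If $Q$ is non-constant, we record it as one of the $Q^i$, with scale $r_n$ and centre $z_n$. If $Q$ is constant, there is a line off the axis. Then $l_n=o(r_n)$, so the axis is also one of the lines. In both cases every line has mass at most $M-\eps_1$, and we apply the induction hypothesis to each of them. The process ends after finitely many steps. The parameters it produces are separated as required.

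Away from the lines, $\nabla\phi_n$ converges strongly on $\Sigma$ at each stage. Indeed, the equation shows that $\phi_n(t)$ and $\partial_t\phi_n(t)$ are equicontinuous in $t$ as distributions. So the traces on $\Sigma$ converge weakly to those of the smooth limit. Their energy densities converge as well, which gives strong convergence.

The remainder $w_n$ thus tends to zero in $L^2$ outside the necks, up to errors that vanish as $j_0\to\infty$ and $l_0\to0$. By \eqref{necksup}, its $L^2$ norm on each dyadic annulus of a neck is uniformly small. Summing over annuli with Cauchy--Schwarz gives the first bound in \eqref{remainder}.

Finally, each of the scales $r_n$ carries a definite amount of energy on $\Sigma$. In the original variables it is therefore at least $c/\|\nabla\phi(t_n)\|_{L^\infty}$. Hence $J_n\lesssim\Gamma(t_n)$. By \eqref{necksum} and \eqref{eta},
$$\|w_n\|_{L^2}^2\lesssim o(1)+\Gamma(t_n)\eta_n^2=o\Big(1+\frac{\Gamma(t_n)}{|\log\tau_n|}\Big).$$
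This proves \eqref{remainder}. When the right side tends to zero, comparing the energy in $B_j(t_n)$ with Theorem \ref{main1} gives $M_j=\sum_{j(i)=j}E(Q^i)$. The proof of Theorem \ref{main2} is complete.

\end{document}
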